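\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tP}{\tilde{P}}
\newcommand{\tQ}{\tilde{Q}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\mkk}{\textsc{Min $k$-Cut}}

\title{A Deterministic Single-Exponential\\ Approximation Scheme for \mkk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\mkk{} asks for a cheapest set of edges whose deletion breaks a weighted graph into at least $k$ pieces. Lokshtanov, Saurabh and Surianarayanan [FOCS 2020] found a randomized $(1+\epsilon)$-approximation that takes time $(k/\epsilon)^{\cO(k)}n^{\cO(1)}$. Li and Vaughn [2026] made the dependence on the size of the graph nearly linear for fixed $k$ and $\epsilon$, but the factor $k^{\cO(k)}$ has remained.

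We remove both this factor and the randomness: a $(1+\epsilon)$-approximate $k$-cut can be computed deterministically in time $(1/\epsilon)^{\cO(k)}n^{\cO(1)}$. On unweighted multigraphs that have a $k$-cut with at most $s$ edges, the same algorithm finds an optimum solution in time $(2+s/k)^{\cO(k)}n^{\cO(1)}$. This improves the known bounds $s^{\cO(k)}n^{\cO(1)}$ and $s^{\cO(s)}n^{\cO(1)}$. It also gives a $2^{\cO(s)}n^{\cO(1)}$ time algorithm, which answers a question of Lokshtanov et al.
\end{abstract}

\section{Introduction}

A \emph{$k$-cut} of an edge weighted graph $G$ is a partition of its vertices into $k$ non-empty parts. Its weight is the total weight of the edges that run between parts. In \mkk{} we seek a $k$-cut of the least possible weight, which we denote by $\opt(G,k)$. The problem is NP-hard, and it is polynomial time solvable for each fixed $k$~\cite{GH94}. This paper concerns the dependence on $k$ that is needed to get within a factor $1+\epsilon$ of the optimum.

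Exact algorithms and polynomial time approximation are both well understood. Random contraction~\cite{KS96} and tree packing~\cite{Tho08} solve the problem in time $n^{2k+\cO(1)}$. Gupta, Harris, Lee and Li~\cite{GHLL22} lowered the exponent to $k$, and Vaughn~\cite{Vau26} to $k-1$, for fixed $k$ and up to logarithmic factors. An exponent $o(k)$ would give the same for \textsc{Clique}~\cite{DEF03}. In polynomial time one can achieve the ratio $2$~\cite{SV95}, and under the Small Set Expansion Hypothesis every smaller constant is NP-hard to achieve~\cite{Man18}.

Gupta, Lee and Li~\cite{GLL18a} showed that time $f(k)n^{\cO(1)}$ suffices for a ratio below $2$. The ratio was reduced to $1.81$~\cite{GLL18b} and then to $5/3+\epsilon$~\cite{KL20}. Lokshtanov, Saurabh and Surianarayanan~\cite{LSS20} reached $1+\epsilon$, with a randomized algorithm that runs in time $(k/\epsilon)^{\cO(k)}n^{\cO(1)}$. Recently Li and Vaughn~\cite{LV26} gave a randomized scheme for unweighted multigraphs with running time $\tilde{\cO}(k^{\cO(1)}m)+(k/\epsilon)^{\cO(k)}n\log^{\cO(k)}n$. All these bounds contain a factor $2^{\Omega(k\log k)}$. As far as we know, no constant ratio below $2$ had been obtained in time $2^{\cO(k)}n^{\cO(1)}$. We obtain every constant ratio above $1$ in this time.

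\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $n$-vertex graph $G$ with non-negative rational edge weights, an integer $k\le n$ and a rational $0<\epsilon\le 1/2$, finds a $k$-cut of weight at most $(1+\epsilon)\opt(G,k)$ in time $(1/\epsilon)^{\cO(k)}n^{\cO(1)}$.
\end{theorem}

Here $n^{\cO(1)}$ includes a polynomial in the length of the input. For unweighted simple graphs the choice $\epsilon=1/n^2$ forces an exact answer. Hence a scheme with running time $f(k)(1/\epsilon)^{o(k)}n^{\cO(1)}$ would solve \textsc{Clique} in time $g(k)n^{o(k)}$ for some $g$. The optimality statement in~\cite{LSS20} rests on the same choice of $\epsilon$. For that choice $\log(k/\epsilon)=\Theta(\log(1/\epsilon))$, so the statement does not conflict with Theorem~\ref{thm:main}.

\paragraph{Overview of the Algorithm.}
The scheme of~\cite{LSS20} samples edges until the optimum has $s=\cO(k\log n/\epsilon^3)$ of them, and then runs an exact $s^{\cO(k)}n^{\cO(1)}$ time algorithm. That algorithm combines a spanning tree from Thorup's packing with dynamic programming over an edge-unbreakable decomposition, and we keep this combination. Two things stand in the way of a single-exponential bound. One is the logarithm lost in sampling, because $(\log n)^k$ is not bounded by $2^{\cO(k)}n^{\cO(1)}$. The other is present even when $s=\cO(k)$: a state of the dynamic program is a partition of a separator, and there can be $k^{\Omega(k)}$ such partitions.

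The second obstacle is familiar from the parameterization by $s$. After work of Kawarabayashi and Thorup~\cite{KT11} and Chitnis et al.~\cite{CCH16}, Cygan et al.~\cite{CKL21} obtained running time $s^{\cO(s)}n^{\cO(1)}$. Whether $2^{\cO(s)}n^{\cO(1)}$ is possible was asked in~\cite{LSS20}. Very recently Anand, Kipouridis and W\k{e}grzycki~\cite{AKW26} and Kumabe~\cite{Kum26} achieved such a bound for \textsc{Minimum Bisection}. Kumabe leaves \mkk{} open and names the number of partitions as the bottleneck. We settle this question too.

\begin{theorem}\label{thm:exact}
There is a deterministic algorithm that, given an unweighted multigraph $G$ and integers $k$ and $s$, finds a $k$-cut with at most $s$ edges or reports that none exists. Its running time is bounded both by $(2+s/k)^{\cO(k)}n^{\cO(1)}$ and by $2^{\cO(s)}n^{\cO(1)}$.
\end{theorem}

Both theorems follow from one trade-off between time and additive error.

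\begin{theorem}\label{thm:additive}
There is a deterministic algorithm that takes an unweighted multigraph $G$ with $n$ vertices and $m$ edges and positive integers $k\le n$, $s$ and $\tau$, and outputs a $k$-cut in time
\[
\Big(2+\frac{s}{k\tau}\Big)^{\cO(k)}(n+m+s+\tau)^{\cO(1)}.
\]
If $\opt(G,k)\le s$, then the output has weight at most $\opt(G,k)+5000k(\tau-1)$.
\end{theorem}

We first use Thorup's packing to order the vertices so that an optimum solution consists of $\cO(k)$ intervals. We then sample edges, but we do not ask the sample to preserve cut values. Weights are always measured in $G$, and the sample only certifies that certain sets are connected. Thus there is no union bound over cuts and no factor $\log n$. The outcome is an auxiliary graph $H$ in which a near-optimal solution cuts $\cO(k)$ edges. This solution splits into \emph{irreducible} partitions, in which each part and the complement of each part are connected in $H$. Color coding allows us to search for these partitions separately.

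Irreducibility removes the second obstacle. Using important cuts in $H$, we show that the irreducible partitions induce only $2^{\cO(k)}$ different partitions on any given set of $\cO(k)$ vertices. Important cuts also yield a recursive decomposition of the vertex set in which all but $\cO(s+k\tau)$ edges of each boundary lie inside one part of the solution.

These exceptional edges are still too many to be treated exactly. The dynamic program therefore rounds the ends of the intervals to a grid, and each rounding costs something. We use a finer grid in subproblems that contain fewer interval ends. With this choice the errors form a geometric series, while the number of states stays single-exponential.

Several steps adapt known ideas. Our sampling lemma is a deterministic relative of that of Karger, Klein and Tarjan~\cite{KKT95}; see~\cite{PR08} for a version of theirs with limited independence. Attaching a sink in order to apply important cuts~\cite{Mar06} is the device behind the anti-isolation lemma, which is usually attributed to Marx and Razgon. In the form of Lemma~\ref{lem:trace}(a) it appears in both~\cite{AKW26} and~\cite{Kum26}. The cluster merging in Section~\ref{sec:decomp} is modeled on hierarchical decompositions for oblivious routing~\cite{Rac02,HHR03}. Our grid points play the role of Arora's portals~\cite{Aro98}, and a precision that depends on the solution is also the idea of sparsity-sensitive patching~\cite{KNW21}.

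\paragraph{Guide to the paper.}
Section~\ref{sec:prelim} fixes notation and states the results we import. Section~\ref{sec:reduction} reduces the problem to irreducible partitions. Section~\ref{sec:decomp} builds the decomposition and Section~\ref{sec:dp} gives the dynamic program; from Section~\ref{sec:reduction} they need only Definition~\ref{def:irr}. Section~\ref{sec:combine} proves Theorems~\ref{thm:main}--\ref{thm:additive}, and Section~\ref{sec:concl} lists open questions.

\section{Notation and Preliminaries}\label{sec:prelim}

Until the proof of Theorem~\ref{thm:main}, all graphs are unweighted multigraphs without loops. We write $\poly$ for a polynomial of absolute constant degree in the sizes of the given graphs and sets and in the values of the given integers. We often use three estimates. For $a\ge1$, a set of size $N$ has $(2+N/a)^{\cO(a)}$ subsets of size at most $a$. The quantity $(2+N/a)^a$ increases with $a$. Finally, $(t/a)^a\le e^t$ for all $a,t>0$.

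\subsection{Graphs, Partitions and Intervals}

For a graph $G$ with vertex set $V$ and $A\subseteq V$, let $\delta_G(A)$ be the set of edges with exactly one end in $A$. An edge \emph{crosses} a partition $\tP$ of $V$ if its ends are in different parts, and $w(\tP)$ is the number of edges of $G$ that cross $\tP$. The quotient $G/\tP$ is obtained by identifying the vertices of each part and deleting loops.

A \emph{block} of a connected graph $K$ with at least two vertices is a maximal connected subgraph without a cutvertex. We use the following standard facts. The blocks partition $E(K)$, every cycle lies in one block, and $\sum_B(|V(B)|-1)=|V(K)|-1$. For a block $B$, each component of $K-E(B)$ contains exactly one vertex of $B$. If a union of blocks is connected, then it contains every path of $K$ between two of its vertices. The vertices of a connected graph without a cutvertex can be ordered so that every prefix and every suffix induces a connected subgraph (an $st$-numbering~\cite{LEC67}).

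We usually have $V=[n]=\{1,\dots,n\}$. Then $\Pi$ denotes the path with edges $\{v-1,v\}$ for $2\le v\le n$; it need not be a subgraph of $G$. A vertex $v$ is a \emph{breakpoint} of $\tP$ if $\{v-1,v\}$ crosses $\tP$. A \emph{run} of $\tP$ is a maximal interval of $[n]$ that lies in one part.

For $\mu:V\to\mathbb{Z}_{\ge0}$ put $\mu(A)=\sum_{v\in A}\mu(v)$. Given a positive integer $\theta$, let
\[
\nu(v)=\lfloor \mu([v])/\theta\rfloor-\lfloor \mu([v-1])/\theta\rfloor .
\]
The \emph{$\theta$-grid} of $\mu$ is the set $\{v:\nu(v)>0\}$. By telescoping,
\begin{equation}\label{eq:grid}
|\nu(I)-\mu(I)/\theta|<1\qquad\text{for every interval } I .
\end{equation}
In particular, an interval that avoids the grid has $\mu(I)\le\theta-1$, and the grid contains every $v$ with $\mu(v)\ge\theta$.

\subsection{Tree Packing and Important Cuts}

\begin{proposition}[\cite{Tho08}]\label{prop:thorup}
Given a connected graph $G$ and an integer $k$, one can compute in deterministic polynomial time a family of spanning trees such that some tree in the family has at most $2k-2$ edges crossing some minimum $k$-cut.
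\end{proposition}

\begin{proposition}[Important cuts; {\cite{Mar06}, \cite[Section 8.2]{CFK15}}]\label{prop:imp}
Given a graph $H$, distinct vertices $x,z$ and an integer $c$, one can compute in time $4^c\poly$ a family of at most $4^c$ vertex sets $R$, each with $x\in R$, $z\notin R$ and $|\delta_H(R)|\le c$, such that the following holds. Every connected set $A$ with $x\in A$, $z\notin A$ and $|\delta_H(A)|\le c$ is contained in a member of the family.
\end{proposition}

\begin{lemma}\label{lem:trace}
Let $H$ be a graph and let $X\subseteq V(H)$.
\begin{enumerate}
\item[(a)] Given $x\in X$ and $c$, one can list in time $8^c\poly$ at most $8^c$ subsets of $X$, including $A\cap X$ for every connected set $A\ni x$ with $|\delta_H(A)|+|A\cap X|\le c$.
\item[(b)] Given $b$, one can list in time $2^{\cO(b+|X|)}\poly$ a family of partitions of $X$ that includes the restriction to $X$ of every partition of $V(H)$ with connected parts and at most $b$ crossing edges.
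\end{enumerate}
\end{lemma}
\begin{proof}
(a) Add a vertex $z$ adjacent to every vertex of $X$, and apply Proposition~\ref{prop:imp}. At most $c$ edges leave $A$ in the new graph, so $A$ lies in one of the sets $R$. Every $R$ has $|R\cap X|\le c$, since each vertex of $R\cap X$ has an edge to $z$. List all subsets of the sets $R\cap X$.

(b) Repeatedly take the first vertex $x\in X$ that is not yet covered, and let $P$ be its unknown part. Branch on the number $|\delta_H(P)|+|P\cap X|$, and then on the set $P\cap X$ using (a). The numbers guessed are positive and sum to at most $c=2b+|X|$. There are at most $2^c$ such sequences, and each leads to at most $8^c$ branches.
\end{proof}

\subsection{Hashing and Sampling}

\begin{proposition}[\cite{NSS95}]\label{prop:hash}
One can compute in time $2^{\cO(t)}n^{\cO(1)}$ a family of functions $[n]\to[t]$ such that every set of at most $t$ elements is mapped injectively by one of them.
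\end{proposition}

For a finite set $E$ and a power of two $M$, affine maps over a field of characteristic two give an explicit \emph{pairwise independent} family of $(|E|+M)^{\cO(1)}$ functions $h:E\to[M]$. That is, a random member takes uniform and pairwise independent values. For $p=1/M$ we call the sets $h^{-1}(1)$ the \emph{$p$-samples} of $E$. By the inequalities of Chebyshev and Markov, a random $p$-sample $S$ and a non-empty set $B\subseteq E$ satisfy
\begin{equation}\label{eq:sample}
\Pr\big[\,|S\cap B|<p|B|/2\,\big]\le\frac{4(1-p)}{p|B|},\qquad
\Pr\big[\,|S\cap B|>2p|B|\,\big]\le\frac12 .
\end{equation}
Our algorithms try all samples. Probability is used only to show that a good one exists.

\begin{lemma}\label{lem:select}
Given a set $E$ and positive integers $a$ and $N$, one can list in time $(2+N/a)^{\cO(a)}\poly$ a family of subsets of $E$ with the following property. For all $A,D\subseteq E$ with $|A|\le a$ and $|D|\le N$, some member $F$ has $A\subseteq F$ and $|F\cap D|\le 2a$.
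\end{lemma}
\begin{proof}
Let $M$ be the power of two with $N\le M<2N$. List $h^{-1}(J)$ for all $h:E\to[M]$ in the pairwise independent family and all $J\subseteq[M]$ with $|J|\le a$. For a random $h$, the set $h^{-1}(h(A))$ contains at most $Na/M\le a$ elements of $D\setminus A$ in expectation.
\end{proof}

\section{Reduction to Irreducible Partitions}\label{sec:reduction}

In this section we replace a partition with few runs by several partitions that are well connected in an auxiliary graph. Throughout, $G$ has vertex set $V=[n]$.

\begin{definition}\label{def:irr}
A \emph{scaffold} is a graph $H$ on $V$ that contains $\Pi$. A partition $\tP$ of $V$ is \emph{$H$-irreducible} if it has at least two parts, every part is connected in $H$, and $H/\tP$ has no cutvertex.
\end{definition}

Note that the complement of each part of an $H$-irreducible partition is also connected in $H$.

\begin{lemma}\label{lem:scaffold}
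Given $G$ and positive integers $t,s,\tau$, one can list in time $(2+s/(t\tau))^{\cO(t)}\poly$ a family of scaffolds with the following property. For every partition $\tP$ with at least two parts, at most $t$ runs and $w(\tP)\le s$, there are a listed scaffold $H$ and $H$-irreducible partitions $\tP_1,\dots,\tP_r$, with $r\le t$, such that
\begin{enumerate}
\item[(i)] their sets of breakpoints are pairwise disjoint and consist of breakpoints of $\tP$;
\item[(ii)] the numbers of edges of $H$ that cross them sum to less than $17t$;
\item[(iii)] $\sum_i(|\tP_i|-1)\ge|\tP|-1$ and $\sum_i w(\tP_i)\le w(\tP)+20t(\tau-1)$.
\end{enumerate}
\end{lemma}

We sample twice, first to connect the parts and then to remove cutvertices from the quotient. One lemma covers both steps.

\subsection{A Deterministic Sampling Lemma}

A \emph{link system} over a set $E$ is a multigraph $\Lambda$ whose edges, called \emph{links}, carry labels from $E$, subject to two conditions.
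\begin{description}
\item[(L1)] Parallel links have different labels.
\item[(L2)] If a set $X$ of nodes is connected in $\Lambda$, then no label occurs on more than two links leaving $X$.
\end{description}
Both conditions survive the deletion of links. For $F\subseteq E$, two nodes are \emph{$F$-connected} if they are joined by a path of links with labels in $F$. We say that $F$ leaves a link \emph{open} if the ends of the link are not $F$-connected.

\begin{lemma}\label{lem:links}
Let $E$ be a set, let $t,s,\tau$ be positive integers, and let $d=2+s/(t\tau)$. One can list in time $d^{\cO(t)}\poly$ a family $\cF$ of subsets of $E$ with the following property. For every $D\subseteq E$ with $|D|\le s$ and every link system $\Lambda$ over $E$ with at most $t$ nodes, some $F\in\cF$ has $|F\cap D|\le 8t$ and leaves at most $10t(\tau-1)$ links open.
\end{lemma}
\begin{proof}
If $\tau=1$, use Lemma~\ref{lem:select} with $a=t$ and $N=s$, and let $A$ be the set of labels of a maximal spanning forest of $\Lambda$. For larger $\tau$ we first give a slower construction, and then apply it to a small ground set.

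\begin{claim}\label{clm:slow}
For all positive integers $t,s,\tau$, such a family can be listed in time $d^{\cO(t)}(|E|+s+\tau)^{\cO(\log 2t)}$, even with the bound $2t(\tau-1)$ on the number of open links.
\end{claim}
\begin{proof}
Let $p$ be the least power of $1/2$ with $p\ge\min\{1,32/\tau\}$, and let $N=\lceil 2ps\rceil=\cO(dt)$. Put $a_i=\lfloor(3/4)^it\rfloor$. There is one round for each of the $\cO(\log 2t)$ indices $i\ge0$ with $a_i\ge1$. Let $\cF_i$ be the union, over all $p$-samples $S$, of the families given by Lemma~\ref{lem:select} for $(S,a_i,N)$. We list all unions $F_0\cup F_1\cup\cdots$ with $F_i\in\cF_i$. Since $\sum_ia_i\le4t$ and $\sum_i a_i\log(t/a_i)=\cO(t)$, we have $\prod_i(2+N/a_i)^{\cO(a_i)}=d^{\cO(t)}$. This gives the time bound.

Fix $D$ and $\Lambda$. We choose the sets $F_i$ in turn, maintaining a partition of the nodes into \emph{active} and \emph{retired} groups. Initially every node is an active group. Before round $i$ there will be at most $a_i$ active groups, and each group will be connected by its own links with labels in $F_0\cup\dots\cup F_{i-1}$.

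For an active group $X$, let $B_X$ be the set of labels of the links from $X$ to other active groups. Round $i$ starts by retiring groups with $|B_X|<\tau$, one at a time, for as long as there is one. Suppose that $a\le a_i$ active groups remain. By~\eqref{eq:sample}, a random $p$-sample misses a given $B_X$ with probability at most $1/8$. So it misses more than half of these sets with probability at most $1/4$. Hence some sample $S$ meets at least half of them and has $|S\cap D|\le N$.

For each $X$ with $S\cap B_X\neq\emptyset$, pick a link from $X$ to another active group with its label in $S$. Some $F_i\in\cF_i$ contains the labels picked and has $|F_i\cap D|\le2a_i$; this is also true when $a=0$. Merge the active groups along the links picked. At least $a/2$ groups take part in a merge, so at most $3a/4$ active groups remain. Their number is therefore at most $a_{i+1}$.

After the last round all groups are retired, and $F=\bigcup_iF_i$ has $|F\cap D|\le8t$. An open link joins two different groups. When the first of the two was retired, the other end of the link was in an active group. By (L2), each of the at most $t$ retirements accounts for at most $2(\tau-1)$ such links.
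\end{proof}

Now let $\tau\ge2$. Let $p$ be the least power of $1/2$ with $p\ge\min\{1,16t^3/\tau\}$, and put
\[
\tau'=\lceil p\tau\rceil,\qquad s'=\lceil2ps\rceil,\qquad u=s'+t^3\tau'.
\]
Then $\tau'\le32t^3$, $s'/(t\tau')=\cO(d)$ and $u=(dt)^{\cO(1)}$. Let $M$ be the least power of two with $M\ge u^2$. Let $\cF'$ be the family of Claim~\ref{clm:slow} for $([M],t,s',\tau')$. Computing it takes time $d^{\cO(t)}(dt)^{\cO(\log 2t)}=d^{\cO(t)}$. We output the sets $S\cap h^{-1}(F')$, where $S$ ranges over the $p$-samples of $E$, the function $h:E\to[M]$ over the pairwise independent family, and $F'$ over $\cF'$.

Fix $D$ and $\Lambda$. Call a pair of nodes \emph{thick} if at least $\tau/t$ links join it. By (L1) and~\eqref{eq:sample}, the probability that less than a $p/2$ fraction of the labels of a thick pair is sampled is at most $1/(4t^2)$. So there is a sample $S$ with $|S\cap D|\le s'$ for which this happens to no thick pair. Form $\Lambda'$ by keeping the links with labels in $S$, and then trimming every pair with more than $2t\tau'$ links to exactly that many.

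The labels of $\Lambda'$ and the elements of $S\cap D$ number at most $u$ in total. As $M\ge u^2$, some $h$ is injective on them. Relabeling by $h$ turns $\Lambda'$ into a link system over $[M]$. Take $F'\in\cF'$ that has $|F'\cap h(S\cap D)|\le8t$ and leaves at most $2t(\tau'-1)$ links of this system open. Let $F=S\cap h^{-1}(F')$. Then $|F\cap D|\le8t$.

A pair that is not $F$-connected in $\Lambda$ is not $F'$-connected in $\Lambda'$. All its links in $\Lambda'$ are then open, so it was not trimmed. Thus thick pairs carry at most $(2/p)\cdot2t(\tau'-1)\le4t\tau$ open links of $\Lambda$. The other pairs carry at most $t\tau$ links altogether. Finally, $5t\tau\le10t(\tau-1)$.
\end{proof}

\subsection{Splitting and Recombining a Solution}

\begin{proof}[Proof of Lemma~\ref{lem:scaffold}]
Let $\cF$ be the family of Lemma~\ref{lem:links} for $(E(G),t,s+10t\tau,\tau)$. We list the multigraphs $\Pi+F_1+F_2$ for all $F_1,F_2\in\cF$. Fix a partition $\tP$ as in the statement.

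\emph{Connecting the parts.} The nodes of our first link system are the runs of $\tP$. Each edge $e$ of $G$ between two different runs of the same part gives a link with label $e$. No label is repeated, so (L1) and (L2) hold. Let $D$ be the set of edges of $G$ crossing $\tP$, and let $F_1$ be the set given by Lemma~\ref{lem:links}. Let $\tQ$ be the refinement of $\tP$ in which two runs share a part exactly when they are $F_1$-connected. It has the same breakpoints as $\tP$, its parts are connected in $H_1=\Pi+F_1$, and
\[
w(\tQ)\le w(\tP)+10t(\tau-1).
\]
An edge of $F_1$ that crosses $\tQ$ also crosses $\tP$. Hence the connected graph $K_1=H_1/\tQ$ has fewer than $9t$ edges. It has between $2$ and $t$ vertices.

\emph{Merging blocks.} The nodes of the second link system are the blocks of $K_1$. For every edge $e$ of $G$ that crosses $\tQ$, fix a path $\gamma_e$ in $K_1$ between the parts containing the ends of $e$. It uses edges of distinct blocks $B_1,\dots,B_\ell$, one block after another. Add the links $B_1B_2,\dots,B_{\ell-1}B_\ell$, all with label $e$. Condition (L1) is clear. Linked blocks share a vertex, so the union of a connected set $X$ of nodes is a connected subgraph of $K_1$. The indices $i$ with $B_i\in X$ are therefore consecutive, which gives (L2).

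Now let $D$ be the set of edges of $G$ crossing $\tQ$, and let $F_2$ be the set given by Lemma~\ref{lem:links}. Put $H=H_1+F_2$ and $K=H/\tQ$. The graph $K$ has fewer than $17t$ edges and fewer than $t$ blocks. For each block $B$ of $K$, let $\tP_B$ be the partition of $V$ given by the components of $K-E(B)$. Its parts are connected in $H$, the edges of $H$ that cross it are exactly those of $B$, and $H/\tP_B$ is isomorphic to $B$. So the partitions $\tP_B$ are $H$-irreducible and satisfy (i) and (ii). Moreover $\sum_B(|\tP_B|-1)=|\tQ|-1\ge|\tP|-1$.

It remains to bound their weights. An edge $e$ of $G$ can cross $\tP_B$ only if it crosses $\tQ$ and $\gamma_e$ uses an edge of $B$. Every block of $K_1$ lies in a block of $K$. If $e'\in F_2$ crosses $\tQ$, then $\gamma_{e'}$ and $e'$ form a cycle of $K$. So $F_2$-connected blocks of $K_1$ lie in the same block of $K$. It follows that $\gamma_e$ passes from one block of $K$ to another only at open links labeled $e$. Summing over $e$ gives $\sum_Bw(\tP_B)\le w(\tQ)+10t(\tau-1)$.
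\end{proof}

The algorithm will find a substitute for each $\tP_i$ separately. The next lemma ensures that the substitutes together create enough parts.

\begin{lemma}\label{lem:recombine}
Let $\tQ_1,\dots,\tQ_r$ be partitions of $V$ with pairwise disjoint sets of breakpoints. Their common refinement has at least $1+\sum_i(|\tQ_i|-1)$ parts and weight at most $\sum_iw(\tQ_i)$.
\end{lemma}
\begin{proof}
The bound on the weight is immediate. For a partition $\tQ$, let $\mathcal{V}(\tQ)$ be the space of vectors $x\in\mathbb{R}^V$ that are constant on parts and have $x_1=0$. Its dimension is $|\tQ|-1$. The linear map $x\mapsto(x_v-x_{v-1})_{v\ge2}$ is injective on vectors with $x_1=0$, and it sends $\mathcal{V}(\tQ_i)$ to vectors supported on the breakpoints of $\tQ_i$. Hence the sum of the spaces $\mathcal{V}(\tQ_i)$ is direct. This sum is contained in the space of the common refinement.
\end{proof}

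\section{An Edge Unbreakable Carving in Single-Exponential Time}\label{sec:decomp}

In this section and the next we fix a graph $G$ on $V=[n]$ with $n\ge2$, a scaffold $H$, and integers $b\ge2$ and $L\ge1$.

\begin{definition}
A \emph{target} is an $H$-irreducible partition that is crossed by fewer than $b$ edges of $H$ and by at most $bL$ edges of $G$.
\end{definition}

A target has at most $b$ runs. Let $G'$ be $G$ together with $L$ copies of every edge of $\Pi$, and put $W=2bL$. At most $W$ edges of $G'$ cross a target. If $|\delta_{G'}(A)|\le W$, then at most $2b$ edges of $\Pi$ leave $A$, so $A$ is a union of at most $2b$ intervals.

A \emph{carving} of a set $S$ is a rooted binary tree whose nodes are non-empty subsets of $S$. The root is $S$, the leaves are the singletons, and every other node is the disjoint union of its two children.

\begin{theorem}\label{thm:carving}
In time $2^{\cO(b)}\poly$ one can compute a carving $\cC$ of $V$ with the following property. For every $U\in\cC$, every target has a part $P$ such that all but at most $121W$ edges of $\delta_{G'}(U)$ have both ends in $P$.
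\end{theorem}

The exponent depends on $b$ and not on the cut size $W$, which may be far larger. For this reason we cannot use the decompositions of~\cite{AKW26,Kum26}.

\subsection{Finding a Balanced Cut}

\begin{lemma}\label{lem:balanced}
Given $\mu:V\to\mathbb{Z}_{\ge0}$ with $\mu(V)\le2|E(G')|$, one can in time $2^{\cO(b)}\poly$ do one of the following.
\begin{enumerate}
\item Find $A\subseteq V$ with $|\delta_{G'}(A)|\le W$, $\mu(A)\ge4W$ and $\mu(V\setminus A)\ge4W$.
\item Correctly report that every target has a part $P$ with $\mu(V\setminus P)\le120W$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each integer $1\le\theta\le\mu(V)$, let $X$ be the $\theta$-grid of $\mu$. Apply Lemma~\ref{lem:trace}(a) to $H$ and $X$, with $c=13b$ and every $x\in X$. For each listed set $Y$ other than $\emptyset$ and $X$, compute a minimum cut of $G'$ that separates $Y$ from $X\setminus Y$. If one of these cuts satisfies the first outcome, return it. Otherwise report the second outcome.

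Suppose that some target has $\mu(V\setminus P)>120W$ for all its parts $P$. We show that a cut is returned. First, there is a union $A$ of parts such that $A$ and $V\setminus A$ are connected in $H$ and both have measure at least $40W$. If some part has measure at least $40W$, take that part. Otherwise order the parts by an $st$-numbering of the quotient of $H$, and take the shortest prefix of measure at least $40W$. Its measure is less than $80W$, while $\mu(V)>120W$.

By symmetry assume $\mu(A)\le\mu(V\setminus A)$. Consider $\theta=\lfloor\mu(A)/(5b)\rfloor$, which is at least $\mu(A)/(10b)$. With $\nu$ as in~\eqref{eq:grid}, we get
\[
|A\cap X|\le\nu(A)\le10b+2b,\qquad \min\{\nu(A),\nu(V\setminus A)\}\ge5b-2b .
\]
As $|\delta_H(A)|<b$, the set $Y=A\cap X$ is listed. The minimum cut computed for $Y$ has at most $|\delta_{G'}(A)|\le W$ edges. So each of its sides is a union of at most $2b$ intervals, and each has $\nu$-value at least $3b$. By~\eqref{eq:grid}, each side has measure at least $b\theta\ge\mu(A)/10\ge4W$.
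\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:carving}]
Write $\delta$ for $\delta_{G'}$. We describe how to process a set $S$ with $|S|\ge2$ and $|\delta(S)|\le2W$, and we begin with $S=V$. We maintain a partition of $S$ into at least two \emph{clusters}, where each cluster $C$ is a singleton or has $|\delta(C)|\le2W$. Initially all clusters are singletons. For $v\in S$ let $\mu(v)$ be the number of edges of $G'$ from $v$ to vertices outside its cluster, and let $\mu$ vanish outside $S$. Thus $\mu(V)=\sum_C|\delta(C)|$. Apply Lemma~\ref{lem:balanced} to $\mu$.

Suppose that it returns a cut. One of the two sides contains the end in $S$ of at most half of the edges of $\delta(S)$. Let $A$ be the intersection of this side with $S$. Then $|\delta(A)|\le2W$, and both $\mu(A)$ and $\mu(S\setminus A)$ are at least $4W$. For a cluster $C$, let $x_C$ be the number of edges between $C\cap A$ and $C\setminus A$. We have $\sum_Cx_C\le W$ and
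\begin{equation}\label{eq:trim}
|\delta(C\setminus A)|=|\delta(C)|+x_C-\mu(C\cap A).
\end{equation}
Call $C$ \emph{bad} if $x_C>\mu(C\cap A)$. Obtain $A'$ from $A$ by removing the vertices of the bad clusters, one cluster at a time. Removing $C\cap A$ takes at least $x_C$ edges out of the boundary and puts at most $\mu(C\cap A)$ edges into it. Hence $|\delta(A')|\le2W$. Also $\mu(A')\ge3W$, so $\emptyset\ne A'\subsetneq S$.

The new clusters are $A'$, the bad clusters, and the non-empty sets $C\setminus A$ for the clusters $C$ that are not bad. By~\eqref{eq:trim} they satisfy the invariant. The sum $\sum_C|\delta(C)|$ changes by
\[
|\delta(A')|+\sum_{C\text{ not bad}}\big(x_C-\mu(C\cap A)\big)\le2W+\sum_{C}\big(x_C-\mu(C\cap A)\big)\le2W+W-4W<0 .
\]
We repeat the step with the new clusters. After at most $2|E(G')|$ repetitions, Lemma~\ref{lem:balanced} reports its second outcome. We then arrange the clusters as the leaves of an arbitrary binary tree with root $S$, and process each non-singleton cluster recursively. Fewer than $n$ sets are processed, which gives the time bound.

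Every node $U$ of the carving is a union of final clusters of some processed set $S$. The final $\mu$ for $S$ counts every edge of $\delta(U)$ at its end in $U$. So each target has a part $P$ that contains this end for all but at most $120W$ edges of $\delta(U)$. At most $W$ further edges have their other end outside $P$.
\end{proof}

\section{A $(2+L/\tau)^{\cO(b)}$ Time Algorithm for Irreducible Partitions}\label{sec:dp}

We keep the notation of Section~\ref{sec:decomp} and fix the carving $\cC$ of Theorem~\ref{thm:carving}. We are also given a positive integer $\tau$, and we put $d=2+L/\tau$.

\begin{theorem}\label{thm:core}
There is a deterministic algorithm that, given $G,H,b,L,\tau$ and an integer $j$, runs in time $d^{\cO(b)}\poly$ and outputs either a $j$-cut of $G$ or nothing. If $\tP$ is a target with $j$ parts, then it outputs a $j$-cut of weight at most $w(\tP)+64b(\tau-1)$.
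\end{theorem}

We may assume $j\le b$. We view a $j$-cut as a surjective \emph{coloring} $V\to[j]$. For a set $Z$ with $1\in Z\subseteq V$ and a function $g$ whose domain contains $Z$, define the step function
\[
g_Z(v)=g\big(\max\{z\in Z:z\le v\}\big)\qquad(v\in V).
\]

The carving may be very deep, so we cannot afford to round at each of its nodes. We use a larger family of subproblems, within which the recursion can be balanced with respect to the unknown target. A \emph{region} is a set $U\setminus U'$, where $U\in\cC$ and $U'$ is either empty or a node of $\cC$ properly contained in $U$. There are $\cO(n^2)$ regions.

\begin{lemma}\label{lem:hierarchy}
Let $B\subseteq V$ and write $\beta(R)=|B\cap R|$. Every region $R$ has a carving whose nodes are regions and in which the sum of $\beta(R')^2$ over the non-leaf nodes $R'$ is at most $8\beta(R)^2$.
\end{lemma}
\begin{proof}
We use induction on $|R|$, the case $|R|=1$ being trivial. Let $R=U\setminus U'$ and $\beta=\beta(R)$. If $\beta=0$, any split of $R$ into two regions will do. When $R\in\cC$ we take its children. Otherwise $U'$ is properly contained in a child $U_1$ of $U$, and we take $U_1\setminus U'$ and $U\setminus U_1$.

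Let $\beta>0$. Call a region \emph{light} if it is a singleton or contains at most $\beta/2$ elements of $B$. We cut $R$ into light regions by at most four splits; a split with an empty side is skipped.

If $U'=\emptyset$, put $M=U$. Otherwise let $U'=U_0\subset U_1\subset\dots\subset U_\ell=U$ be the path from $U'$ to $U$ in $\cC$, and let $i$ be least with $\beta(U_i\setminus U')>\beta/2$. Split $R$ into $U\setminus U_i$ and $U_i\setminus U'$. Split the latter into $U_{i-1}\setminus U'$ and $M=U_i\setminus U_{i-1}$. In both cases $M\in\cC$, and all other pieces are light. If $M$ is not light, let $M'\subseteq M$ be a minimal node of $\cC$ with $\beta(M')>\beta/2$. Split $M$ into $M\setminus M'$ and $M'$, and split $M'$ into its children unless it is a singleton.

All pieces are now light, so they are proper subsets of $R$ and we can carve them by induction. The sum is at most $4\beta^2+8\cdot(\beta/2)\cdot\beta=8\beta^2$.
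\end{proof}

The next lemma supplies the states of the dynamic program. We prove it in Section~\ref{sec:anchors}.

\begin{lemma}\label{lem:anchors}
For every region $R$ one can list in time $d^{\cO(b)}\poly$ a family $\cZ(R)$ of subsets of $V$, each containing $1$ and of size at most $b$, with the following property. Let $f^*$ be the coloring of a target that has $\beta$ breakpoints in $R$. Then for some $Z\in\cZ(R)$, the number of edges of $\delta_G(R)$ whose end $v\in R$ has $f^*_Z(v)\ne f^*(v)$ is at most $4(\tau-1)\beta^2/b$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:core} assuming Lemma~\ref{lem:anchors}]
For singleton regions we redefine $\cZ(\{v\})=\{\{1,v\}\}$. For a region $R$ and functions $f:R\to[j]$ and $g:V\to[j]$, let
\[
c_R(f,g)=\big|\{uv\in E(G[R]):f(u)\ne f(v)\}\big|+\big|\{uv\in\delta_G(R):v\in R,\ f(v)\ne g(v)\}\big| ,
\]
where edges are counted with multiplicity.

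\emph{The table.} A \emph{state} is a tuple $(R,Z,g,I)$, where $R$ is a region, $Z\in\cZ(R)$, $g:Z\to[j]$ and $I\subseteq[j]$. A \emph{candidate} for this state is a function $f:R\to[j]$ with image $I$, and its \emph{value} is $c_R(f,g_Z)$. The table keeps, for each state, a candidate of least value among those offered to it. States that receive no offer are not stored.

A permutation of $[j]$ maps states to states and candidates to candidates, and it preserves values. We store only one state from each orbit. It is the one in which the colors of $g$ first appear along $Z$ in the order $1,2,\dots$, and the remaining colors of $I$ come next. Every read or write renames the colors accordingly, in polynomial time.

\emph{The algorithm.} We process the regions by increasing size. For $R=\{v\}$ and every $g:\{1,v\}\to[j]$, offer the function $v\mapsto g(v)$ to the state $(R,\{1,v\},g,\{g(v)\})$. For a larger region $R$, go through all partitions of $R$ into two regions $R_1,R_2$ and all $Z\in\cZ(R)$, $Z_1\in\cZ(R_1)$ and $Z_2\in\cZ(R_2)$. Apply Lemma~\ref{lem:trace}(b) to $H$ and $Y=Z\cup Z_1\cup Z_2$. Turn each listed partition of $Y$ with at most $j$ classes into one function $g:Y\to[j]$, by giving the classes distinct colors in an arbitrary way. For all $I_1,I_2\subseteq[j]$ such that the two states $(R_i,Z_i,g|_{Z_i},I_i)$ hold candidates $f_i$, offer $f_1\cup f_2$ to $(R,Z,g|_Z,I_1\cup I_2)$.

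At the end, output a stored candidate of least value among the states with $R=V$ and $I=[j]$, if there is one. It is a $j$-cut, and its value is its weight. Since $|Y|\le3b$ and $j\le b$, the running time is $d^{\cO(b)}\poly$.

\emph{The analysis.} Let $f^*$ be a coloring for the target $\tP$. Take the carving of $V$ given by Lemma~\ref{lem:hierarchy} for the set $B$ of breakpoints of $\tP$. For a non-leaf node $R$, let $Z_R$ be the set given by Lemma~\ref{lem:anchors} and let $e_R$ be the number of edges counted there. For a leaf $R=\{v\}$, let $Z_R=\{1,v\}$ and $e_R=0$. In both cases
\begin{equation}\label{eq:shift}
|c_R(f,f^*_{Z_R})-c_R(f,f^*)|\le e_R\qquad\text{for every }f:R\to[j].
\end{equation}
Let $\Delta_R$ be the sum of $e_{R'}$ over $R$ and all nodes $R'$ below it. Let $w_R$ be the number of edges of $G[R]$ that cross $\tP$. We show by induction that the state $(R,Z_R,f^*|_{Z_R},f^*(R))$ holds a candidate of value at most
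\[
w_R+2\Delta_R-e_R .
\]
This statement does not depend on how the parts of $\tP$ are numbered. It is true at the leaves.

Let $R$ have children $R_1$ and $R_2$. The restriction of $\tP$ to $Y=Z_R\cup Z_{R_1}\cup Z_{R_2}$ is listed, and the algorithm turns it into some function $g$. Renumber the parts so that $f^*|_Y=g$. For $I_i=f^*(R_i)$ the algorithm reads candidates $f_i$. By induction and~\eqref{eq:shift}, they satisfy $c_{R_i}(f_i,f^*)\le w_{R_i}+2\Delta_{R_i}$. Let $f=f_1\cup f_2$. If $f$ gives different colors to the ends of an edge between $R_1$ and $R_2$, then this edge crosses $\tP$, or $f$ differs from $f^*$ at one of its ends. Therefore
\[
c_R(f,f^*)\le c_{R_1}(f_1,f^*)+c_{R_2}(f_2,f^*)+(w_R-w_{R_1}-w_{R_2})\le w_R+2\Delta_R-2e_R .
\]
One more use of~\eqref{eq:shift} completes the induction.

At the root, Lemmas~\ref{lem:hierarchy} and~\ref{lem:anchors} give $\Delta_V\le\frac{4(\tau-1)}{b}\cdot8b^2$. So the output has weight at most $w(\tP)+64b(\tau-1)$.
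\end{proof}

\subsection{Rounding the Boundary of a Region}\label{sec:anchors}

Given a target and a set $X\subseteq V$, call $z\in X$ a \emph{change point} of $X$ if it has a predecessor in $X$ and this predecessor lies in a different part. We first show that small sets of change points can be listed even when $X$ is large.

\begin{lemma}\label{lem:changes}
Given $X_1,X_2\subseteq V$ and integers $a,N$ with $1\le a\le b\le N$, one can list in time $2^{\cO(b)}(2+N/a)^{\cO(a)}\poly$ a family of sets with the following property. If a target has parts $P_1,P_2$, possibly equal, with $|X_i\setminus P_i|\le N$ for $i=1,2$, then every set of at most $a$ change points of $X=X_1\cup X_2$ is listed.
\end{lemma}
\begin{proof}
For each $i$ we first list a family that contains every $A\subseteq X_i\setminus P_i$ with $|A|\le a$. Lemma~\ref{lem:select}, applied to $(X_i,a,N)$, lists a set $F$ with $A\subseteq F$ and $|F\setminus P_i|\le2a$. The set $V\setminus P_i$ is connected in $H$, and fewer than $b$ edges of $H$ leave it. So if $F\setminus P_i$ is non-empty, it is listed by Lemma~\ref{lem:trace}(a) for the set $F$, with $c=b+2a$ and some $x\in F$. We try all $F$ and $x$, and we take the empty set and all subsets of each listed set of size at most $2a$.

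Call the vertices of $(X_1\setminus P_1)\cup(X_2\setminus P_2)$ \emph{exceptional}. Let $Z$ be a set of at most $a$ change points. Let $Z'$ consist of those $z\in Z$ for which $z$ or its predecessor in $X$ is exceptional. Choose one such exceptional vertex for each $z\in Z'$. The chosen vertices form a set $A_1\cup A_2$, where $A_i$ belongs to the $i$-th family above. We obtain $Z'$ by trying all subsets of the at most $4a$ vertices that are in $A_1\cup A_2$ or follow one of its members in $X$.

It remains to find $Z\setminus Z'$. Call $z\in X$ a \emph{switch} if it has a predecessor $y$ in $X$ and exactly one of $y,z$ is in $X_1$. The algorithm knows the switches. Suppose that neither $y$ nor $z$ is exceptional. If $z$ is not a switch, then both lie in $P_1$ or both lie in $P_2$. If $z$ is a switch, then one lies in $P_1$ and the other in $P_2$. Hence $Z\setminus Z'$ consists of switches, and it is empty when $P_1=P_2$. When $P_1\ne P_2$, every switch is a change point, is exceptional, or follows an exceptional vertex. There are then at most $b+4N\le5N$ switches. So it suffices to try all sets of at most $a$ switches if there are at most $5N$ switches, and only the empty set otherwise.
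\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anchors}]
Write $R=U\setminus U'$. For $v\in R$, let $\mu_1(v)$ and $\mu_2(v)$ be the numbers of edges of $G'$ from $v$ to $V\setminus U$ and to $U'$, respectively. Both functions vanish outside $R$. By Theorem~\ref{thm:carving}, the target has parts $P_1,P_2$ with $\mu_i(V\setminus P_i)\le121W$. (If $U'=\emptyset$, any part serves as $P_2$.)

We take the union of our lists over all $0\le\beta<b$, so we may assume that $\beta$ is known. Put
\[
a=\max\{\beta,1\},\qquad\theta=\min\{L,\lceil\tau a/b\rceil\}.
\]
Let $X_i$ be the $\theta$-grid of $\mu_i$, and let $X_i^\circ=\{v:\mu_i(v)\ge L\}\subseteq X_i$. Add the vertex $1$ to $X_1$ and to $X_1^\circ$. Put $X=X_1\cup X_2$ and $X^\circ=X_1^\circ\cup X_2^\circ$. Then $X\subseteq R\cup\{1\}$. By the construction of $G'$, the set $X^\circ$ contains every vertex of $R$ that has a neighbor on $\Pi$ outside $R$. Let $Z$ consist of $1$ and all change points of $X$. The target has at most $b$ runs, so $|Z|\le b$. Also $f^*_Z=f^*_X$.

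\emph{The error of $Z$.} Call a maximal interval of $V\setminus X$ a \emph{gap}. Let $v\in R$ have $f^*_X(v)\ne f^*(v)$, and let $y$ be the last vertex of $X$ before $v$. The first vertex of each maximal interval of $R$ is in $X$, so $\{y,\dots,v\}\subseteq R$. Hence the gap containing $v$ contains a breakpoint that lies in $R$. There are at most $\beta$ such gaps. By~\eqref{eq:grid}, each has measure at most $\theta-1$ under each $\mu_i$. So at most $2(\theta-1)\beta$ edges are counted in the statement. This number is $0$ if $\tau=1$ or $\beta=0$. Otherwise $\theta-1\le\tau\beta/b\le2(\tau-1)\beta/b$, which gives the required bound.

\emph{Listing $Z$.} Let $z$ be a change point of $X$, with predecessor $y$. Call $z$ \emph{inner} if $\{y+1,\dots,z\}\subseteq R$, and \emph{outer} otherwise. These intervals are disjoint and each contains a breakpoint, so there are at most $a$ inner change points. As $V\setminus P_i$ is a union of at most $b$ intervals, \eqref{eq:grid} gives
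\[
|X_i\setminus P_i|\le N:=\lceil121W/\theta\rceil+b+1=\cO(db^2/a).
\]
Lemma~\ref{lem:changes} therefore lists the set of inner change points in time
\[
2^{\cO(b)}\,(db^2/a^2)^{\cO(a)}\poly=d^{\cO(b)}\poly .
\]

If $z$ is outer, then some vertex strictly between $y$ and $z$ is not in $R$. Since $y$ and $z$ are consecutive in $X$, the vertex $z$ begins a maximal interval of $R$, and $y$ either ends one or equals $1$. So both are in $X^\circ$, and $z$ is a change point of $X^\circ$. We have $|X_i^\circ\setminus P_i|\le121W/L+1=242b+1$. Lemma~\ref{lem:changes}, applied to $X_1^\circ,X_2^\circ$ with $b$ in place of $a$, lists the set of outer change points in time $2^{\cO(b)}\poly$.

We put into $\cZ(R)$ every union of $\{1\}$ with one set from each of the two lists, provided that it has size at most $b$. One of these unions is $Z$.
\end{proof}

\section{Putting the Pieces Together: Proofs of Theorems~\ref{thm:main}--\ref{thm:additive}}\label{sec:combine}

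\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Merging parts never increases the weight. So it is enough to find few edges whose deletion leaves at least $k$ components. Suppose that $G$ has $c$ components. If $c\ge k$ we are done. Otherwise pick one vertex in each component and identify these vertices. For every edge set $F$, this lowers the number of components of $G-F$ by exactly $c-1$. We obtain an equivalent instance with parameter $k-c+1$, and the claimed bounds on time and error are monotone in $k$. Thus we may assume that $G$ is connected and $k\ge2$.

Put $t=4k$. For each tree of Proposition~\ref{prop:thorup}, number the vertices $1,\dots,n$ in a depth-first preorder of the tree. Go through all scaffolds $H$ of Lemma~\ref{lem:scaffold} and all functions $\varphi:[n]\to[t]$ of Proposition~\ref{prop:hash}. For each choice, perform the following color coding~\cite{AYZ95} steps.
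\begin{enumerate}
\item For each $J\subseteq[t]$, identify $v$ with $v-1$ in both $G$ and $H$ whenever $v\ge2$ and $\varphi(v)\notin J$, and delete loops. The image of $\Pi$ is again a path, so the image of $H$ is a scaffold. Skip $J$ if only one vertex remains.
\item For all $2\le j\le t$ and $2\le b\le17t$, run Theorem~\ref{thm:core} on these graphs with $L=\lceil(s+20t\tau)/b\rceil$. Let $\tQ(J,j)$ be the lightest output over all $b$, if there is one, viewed as a partition of $V$. Each of its breakpoints $v$ has $\varphi(v)\in J$.
\item By dynamic programming over the subsets of $[t]$, find pairs $(J_1,j_1),\dots,(J_r,j_r)$ that minimize $\sum_iw(\tQ(J_i,j_i))$, subject to the sets $J_i$ being disjoint and $\sum_i(j_i-1)\ge k-1$. If such pairs exist, take the common refinement of the partitions $\tQ(J_i,j_i)$. It has at least $k$ parts by Lemma~\ref{lem:recombine}. Merge parts until exactly $k$ remain.
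\end{enumerate}
We output the lightest $k$-cut found, or an arbitrary one if none was found.

Let $d=2+s/(k\tau)$. In step 2 we have $2+L/\tau=\cO(dt/b)$ and $b\le17t$. So one call takes time $(2+dt/b)^{\cO(b)}\poly=d^{\cO(k)}\poly$. There are $d^{\cO(k)}\poly$ calls, and each execution of step 3 takes time $3^t\poly$. This proves the time bound.

Suppose that $\opt(G,k)\le s$. Consider a minimum $k$-cut $\tP$ and a tree in the family with at most $2k-2$ edges crossing it. A depth-first walk uses each tree edge twice, and for each breakpoint $v$ it uses a crossing edge between its first visits to $v-1$ and $v$. So $\tP$ has at most $4k-3\le t$ runs. Let $H$ and $\tP_1,\dots,\tP_r$ be as in Lemma~\ref{lem:scaffold}, and let $\varphi$ be injective on the breakpoints of $\tP$.

Let $J_i$ be the image under $\varphi$ of the breakpoints of $\tP_i$. These sets are disjoint by (i). Let $b_i$ be one more than the number of edges of $H$ crossing $\tP_i$. By (ii), we have $2\le b_i\le17t$ and $\sum_ib_i\le18t$. The identifications made for $J_i$ take place inside parts of $\tP_i$, and $w(\tP_i)\le s+20t\tau$ by (iii). Hence $\tP_i$ is a target in the call with $J=J_i$, $j=|\tP_i|$ and $b=b_i$. By (iii), the pairs $(J_i,|\tP_i|)$ are feasible in step 3. The output therefore has weight at most
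\[
\sum_i\big(w(\tP_i)+64b_i(\tau-1)\big)\le\opt(G,k)+(20+64\cdot18)\,t(\tau-1)\le\opt(G,k)+5000k(\tau-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We may assume $1\le s\le m$. The first bound is Theorem~\ref{thm:additive} with $\tau=1$. For the second, make $G$ connected as in the previous proof. A $k$-cut of a connected graph has at least $k-1$ edges, so we reject if now $k>s+1$. Otherwise $(2+s/k)^k\le2^ke^{s/2}=2^{\cO(s)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We round the weights as in~\cite{LSS20}. Let $G$ have $m$ edges with weights $w_e$, and write $\opt=\opt(G,k)$. The deterministic algorithm of Saran and Vazirani~\cite{SV95} finds in polynomial time a $k$-cut whose weight $\omega$ satisfies $\opt\le\omega\le2\opt$. If $\omega=0$ we return it. Otherwise put
\[
u=\frac{\epsilon\omega}{4m},\qquad s=\Big\lceil\frac{4m}{\epsilon}\Big\rceil+m,\qquad\tau=1+\Big\lfloor\frac{m}{5000k}\Big\rfloor .
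\]
Let $G^\star$ be the multigraph in which each edge $e$ is replaced by $\lceil\min\{w_e,2\omega\}/u\rceil$ parallel edges. It has $\cO(m^2/\epsilon)$ edges, and $\opt(G^\star,k)\le\opt/u+m\le s$.

Run Theorem~\ref{thm:additive} on $(G^\star,k,s,\tau)$. Since $k\tau\ge m/5000$, we have $s/(k\tau)=\cO(1/\epsilon)$. So the running time is $(1/\epsilon)^{\cO(k)}n^{\cO(1)}$. Since $5000k(\tau-1)\le m$, the output is crossed by at most $\opt/u+2m$ edges of $G^\star$. Summing over the edges $e$ of $G$ that cross it,
\[
\sum_e\min\{w_e,2\omega\}\le\opt+2mu=\opt+\frac{\epsilon\omega}{2}.
\]
The right side is less than $2\omega$, so no crossing edge has $w_e\ge2\omega$. The left side is therefore the true weight of the output, and it is at most $(1+\epsilon)\opt$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that \mkk{} has a deterministic approximation scheme with running time $(1/\epsilon)^{\cO(k)}n^{\cO(1)}$, and an exact algorithm that is single-exponential in the number of cut edges. We did not optimize the constants in the exponents. For fixed $k$ and $\epsilon$ the randomized scheme of Li and Vaughn~\cite{LV26} has a much better dependence on the size of the graph, and it would be interesting to combine the two advantages. Our recombination step counts parts regardless of what they contain, so it does not apply to \textsc{Steiner Cut}, where every part must contain a terminal. We leave open whether that problem can also be solved in time $2^{\cO(s)}n^{\cO(1)}$.

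\end{document}
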